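\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}

\title[A logarithmic boundary law for fractional gradients]{Boundary regularity and a logarithmic boundary law for integral functionals involving fractional gradients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how minimizers of convex integral functionals of the Riesz fractional gradient, or of its finite-horizon truncation, attain their complementary values. For the model energy $\frac1p\int|D^s_\delta u|^p$, in every dimension $n\ge2$ and for all $s\in(0,1)$ and $p\in(1,\infty)$, the minimizer departs from its datum at almost every boundary point like a multiple of $d^s|\log d|^{2/p-1}$, where $d$ is the distance to the boundary. The coefficient satisfies a Pohozaev identity with an explicit constant, which shows that it does not vanish in general. Hence the $C^s$-regularity known for the fractional Laplacian fails for every $p<2$, and the Hopf lemma fails for every $p>2$. For general uniformly convex vectorial integrands with $p$-growth, we prove H\"older continuity up to the boundary if $n<2+sp$; in the plane, every exponent below $s$ is attained. The proofs use no barriers and no comparison principle for the nonlinear equation.
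\end{abstract}

\maketitle

\section{Introduction}

Variational models built on nonlocal gradients replace the derivative of a deformation by a weighted average of difference quotients. They admit rougher competitors than classical models, and their Dirichlet conditions are imposed on a set of positive volume. The prototype is the Riesz fractional gradient $D^s$, whose variational theory was initiated by Shieh \& Spector \cite{SS1,SS2}. Its truncation $D^s_\delta$ to a finite horizon is due to Bellido, Cueto \& Mora-Corral \cite{BCM}. Both operators are classical gradients of a convolution. Cueto, Kreisbeck \& Sch\"onberger \cite{CKS} turned this fact into an isomorphism of function spaces and used it to import lower semicontinuity, relaxation and homogenization from the local theory, see also \cite{KS}. A reduction of the same kind gives interior regularity \cite{SSS}.

Such reductions stop at the boundary, because convolution destroys complementary values. For linear equations the boundary behavior is nevertheless well understood. Solutions of the Dirichlet problem for $(-\Delta)^s$ are of class $C^{0,s}$ and behave like $d^s$, with $d$ the distance to the boundary \cite{RS1,Gru}, and the quotient $u/d^s$ enters the Pohozaev identity of Ros-Oton \& Serra \cite{RS2}. The rate $d^s$ persists for the fractional $p$-Laplacian of Gagliardo type, where barriers can be used \cite{IMS,IM}. For nonlinear equations involving the fractional gradient, beginning with
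\begin{equation}\label{pLap}
-\Div^s\bigl(|D^su|^{p-2}D^su\bigr)=b,
\end{equation}
no comparison principle is available (for the linear case, see \cite{BGR}). To our knowledge, the best results up to the boundary are the Besov estimates of \cite{BDR}, and the rate at which solutions attain their data has not been identified for any $p\neq2$. The purpose of this paper is to find this rate. It turns out not to be $d^s$.
\medskip

The set-up is the following. Let $n\geq2$, $s\in(0,1)$, $p\in(1,\infty)$ and $\delta\in(0,\infty]$, where $D^s_\infty:=D^s$. Let $O\subset\R^n$ be a bounded open set of class $C^1$ with \emph{inner} unit normal $\nu$. Given $g\in C_c^\infty(\R^n;\R^m)$ and $b\in W^{1,\infty}(\R^n;\R^m)$, we study the minimizer $u$ of
\begin{equation}\label{functional}
\mathcal F(u)=\int_{\R^n}f(D^s_\delta u)\,dx-\int_O b\cdot u\,dx,\qquad u\in H^{s,p}(\R^n;\R^m),\quad u=g\text{ a.e.\ in }O^c.
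\end{equation}
The integrand $f$ is uniformly convex with $p$-growth in the sense of \eqref{H}. For $\delta<\infty$ and $O=\Omega_{-\delta}$, this is the complementary-value problem on $H^{s,p,\delta}_g(\Omega;\R^m)$ from \cite{CKS}. The \emph{model case} is $m=1$ and $f=\frac1p|\cdot|^p$, which leads to \eqref{pLap} if $\delta=\infty$. Our contributions are these.
\smallskip

\textit{(1) The boundary law.} In the model case, and if $O$ is of class $C^{1,\alpha}$, there is $\Theta\in L^p(\partial O)$ such that
\begin{equation}\label{lawintro}
u-g\approx\Theta\,d^s\,|\log d|^{\frac2p-1}\qquad\text{and}\qquad D^s_\delta u\approx K\Theta\,|\log d|^{\frac2p}\,\nu
\end{equation}
at almost every boundary point, in the sense of blow-up limits (Theorem~\ref{th:law}). Here
\begin{equation}\label{K}
K:=\frac{p\,\Gamma(1+s)\cos(\pi s/2)}{2\pi}.
\end{equation}
The familiar rate $d^s$ is thus particular to $p=2$.
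\smallskip

\textit{(2) A Pohozaev identity.} For $g=0$ and $\delta=\infty$, the coefficient in \eqref{lawintro} satisfies
\[
-\frac{p-1}{2}\,\Gamma(1+s)^2K^{p-2}\int_{\partial O}|\Theta|^p\,x\cdot\nu\,d\Hn=\int_O\Bigl(\Bigl(n+s-\frac np\Bigr)b+x\cdot\nabla b\Bigr)u\,dx.
\]
A finite horizon adds one explicit term (Theorem~\ref{th:poho}). For $p=2$ one recovers the identity of \cite{RS2} with its constant. It follows that, for $p<2$, the solution of \eqref{pLap} with $b=1$ and $g=0$ is not in $C^{0,s}$ on any smooth domain, not even on a ball. For $p>2$, a bound $u\geq c\,d^s$ with $c>0$ holds near no boundary point (Corollary~\ref{cor:fail}).
\smallskip

\textit{(3) Regularity up to the boundary.} For general $f$ and $m$, we show in Theorem~\ref{th:reg} that
\[
u\in C^{0,t}(\R^n;\R^m)\qquad\text{for all }0<t<s-\frac{n-2}{p}.
\]
In the plane, minimizers are therefore H\"older continuous with every exponent below $s$, and their nonlocal gradients lie in every $L^q$ with $p\le q<\infty$. By (2), neither endpoint can be included in general. For scalar problems with $n\geq2+sp$, continuity at \emph{every} boundary point remains open.
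\medskip

All three results come from one identity, obtained by testing the Euler--Lagrange equation with a localized translation of the minimizer into the domain. Such translations were introduced by Savar\'e \cite{Sav} and have been used for nonlocal Besov estimates in \cite{BN,BDR}; our Proposition~\ref{pr:key}\,$(i)$ is an estimate of that type. The new step is to retain the leading term instead of estimating it. This term is a nonnegative measure on $\partial O$, a configurational force in the spirit of Eshelby \cite{Esh}. We show that it has a density $J$, and that $J$ acts as a conserved quantity across scales. If $A(L)$ is the mean of $D^s_\delta u$ at scale $e^{-L}$ around a typical boundary point, the conservation law reads, asymptotically, $|A|^{p-2}|\dot A|^2=\mathrm{const}\cdot J$. Integrating it produces the exponent $2/p$ in \eqref{lawintro}.

Section~\ref{sec:prelim} collects notation and linear tools, and Section~\ref{sec:trans} derives the translation identity. Regularity is proved in Section~\ref{sec:reg}. Section~\ref{sec:flux} analyzes the boundary measure, in preparation for the boundary law in Section~\ref{sec:law}. The Pohozaev identity and its consequences follow in Section~\ref{sec:poho}.

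\section{Preliminaries and technical tools}\label{sec:prelim}

\subsection{Notation}
We write $B_R=B(0,R)$, $d=\operatorname{dist}(\cdot,\partial O)$, $\tau_zG=G(\cdot-z)$ and $G_{x,r}=G(x+r\,\cdot)$. Integrals without a domain are over $\R^n$, and $\widehat\varphi(\xi)=\int\varphi\, e^{-ix\cdot\xi}\,dx$. The constants $c,C>0$ and the small exponent $\eps>0$ may depend on the data and change from line to line. The symbol $\simeq$ denotes equality up to such constants. Tails are measured with the integrable weight
\[
\omega(y)=(1+|y|)^{-n-\kappa},\qquad\kappa=\min\{s,1-s\},
\]
which satisfies $\omega*\omega\leq C\omega$. We set $L^q_\omega=L^q(\R^n,\omega\,dy)$, with norm $\norm{\cdot}_{q,\omega}$.

\subsection{Nonlocal calculus}
Let $w_\delta\in C_c^\infty(B_\delta)$ be a radial cut-off function as in \cite[Section~2.2]{CKS}, so that $w_\delta=1$ near the origin, and let $w_\infty=1$. For $\varphi\in C_c^\infty(\R^n)$,
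\[
D^s_\delta\varphi(x)=c_{n,s}\int\bigl(\varphi(x)-\varphi(y)\bigr)\frac{x-y}{|x-y|^{n+s+1}}\,w_\delta(x-y)\,dy,
\]
where $c_{n,s}$ is chosen so that $D^s$ has the symbol $i\xi|\xi|^{s-1}$. By \cite[Lemma~2.16]{CKS}, the functions $u\in L^p$ with $D^s_\delta u\in L^p$ form the Bessel potential space $H^{s,p}(\R^n)$, and
\begin{equation}\label{compare}
D^s_\delta u=D^su+k_\delta*u,\qquad k_\delta(x)=c_{n,s}(1-w_\delta(x))\frac{x}{|x|^{n+s+1}}.
\end{equation}
The kernel $k_\delta$ and all its derivatives lie in $L^1\cap L^\infty$. The field $D^s_\delta u$ is curl-free. If $u$ has compact support, it is smooth and of order $|x|^{-n-s}$ near infinity.

Set $\Lambda=(-\Delta)^{(1-s)/2}$, so that $\Lambda D^s=\nabla$. For Lipschitz functions $\varphi$ supported in $B_R$,
\begin{equation}\label{decay}
|\Lambda\varphi|+|D^s\varphi|\leq C_R\norm{\varphi}_{W^{1,\infty}}\,\omega,\qquad\int\Lambda\varphi\,dy=0,\qquad\int D^s\varphi\,dy=0.
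\end{equation}
Thus $\Lambda$ and $D^s$ map $L^1_\omega$ continuously into distributions and annihilate constants. On functions of one coordinate they act as their one-dimensional counterparts, as one sees by restricting the symbols. For $\eta\in C_c^\infty(\R^n)$ and $G\in L^1_\omega$, we define the commutator
\[
T_\eta G:=D^s(\eta\,\Lambda G)-\eta\nabla G,
\]
which acts componentwise on vector-valued $G$.

\begin{lemma}[Commutator estimate]\label{le:comm}
Let $q\in(1,\infty)$ and $R>0$. There are $k\in\mathbb N$ and $C>0$ such that
\[
\int|S|\,|T_\eta G|\,dy\leq C\norm{\eta}_{C^k}\norm{S}_{q',\omega}\norm{G}_{q,\omega}
\]
for all $\eta\in C_c^\infty(B_R)$, $G\in L^q_\omega$ and $S\in L^{q'}_\omega$. Moreover, $T_\eta1=0$ and $\int T_\eta G\,dy=\int G\,\nabla\eta\,dy$.
\end{lemma}

\begin{proof}
For $|x|>2R$, the value $T_\eta G(x)$ is the action of $\Lambda G$ on $y\mapsto-c_{n,s}\eta(y)(x-y)|x-y|^{-n-s-1}$. By \eqref{decay}, it is bounded by $C\norm{\eta}_{C^1}\norm{G}_{1,\omega}\,\omega(x)$. It remains to estimate $T_\eta G$ in $L^q(B_{3R})$.

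Take $\zeta\in C_c^\infty(\R^n)$ with $\zeta=1$ on $B_{4R}$. All derivatives of $\Lambda((1-\zeta)G)$ are bounded on $B_R$ by $C\norm{G}_{1,\omega}$, which settles the contribution of $(1-\zeta)G$. For $\zeta G$, multiply the symbols of $D^s$ and $\Lambda$ by a smooth function that vanishes near $0$ and equals one outside $B_1$, and call the resulting operators $D_1$ and $\Lambda_1$. The differences $D^s-D_1$ and $\Lambda-\Lambda_1$ are convolutions with functions all of whose derivatives are bounded. They are applied to compactly supported distributions, so they contribute bounded terms. What is left is
\[
D_1\eta\Lambda_1-\eta\nabla=[D_1,\eta]\Lambda_1+\eta(D_1\Lambda_1-\nabla).
\]
This is a pseudodifferential operator of order zero. It is bounded on $L^q$, with norm controlled by finitely many derivatives of $\eta$ \cite[Chapter~VI]{Ste}. The last two claims follow from \eqref{decay} and the density of $C_c^\infty(\R^n)$ in $L^q_\omega$.
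\end{proof}

\begin{lemma}[Poincar\'e inequality with tails]\label{le:poinc}
For $\varphi\in H^{s,p}(\R^n)$, $A\in\R^n$ and $R>0$,
\[
\int_{B_R}\int_{B_R}|\varphi(x)-\varphi(y)|\,dx\,dy\leq C_R\norm{D^s\varphi-A}_{1,\omega}.
\]
\end{lemma}

\begin{proof}
By density, let $\varphi\in C_c^\infty(\R^n)$. The fractional fundamental theorem of calculus \cite{SS1,CS} states that
\[
\varphi(x)-\varphi(y)=\int\bigl(\mathcal K(x-z)-\mathcal K(y-z)\bigr)\cdot D^s\varphi(z)\,dz,
\]
where $\mathcal K(z)$ is a multiple of $z|z|^{s-n-1}$. The bracket has integral zero in $z$, so $D^s\varphi$ may be replaced by $D^s\varphi-A$. Its modulus, integrated over $x,y\in B_R$, is at most $C_R(1+|z|)^{s-n-1}\leq C_R\,\omega(z)$.
\end{proof}

We also use the following mean value property. For $t\in\{1-s,1+s\}$, there is a probability density $\pi_t\simeq(1+|\cdot|)^{-n-t}$ such that every $G\in L^1_\omega$ with $(-\Delta)^{t/2}G=0$ in an open set $D$ has a representative that is continuous in $D$ and satisfies
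\begin{equation}\label{mvp}
G(x)=\int\pi_t(y)\,G(x+ry)\,dy\qquad\text{whenever }B(x,r)\Subset D.
\end{equation}
Indeed, distributional solutions are reproduced by the Poisson kernels $c\varrho^t(|y|^2-\varrho^2)^{-t/2}|y|^{-n}$, $|y|>\varrho$, of balls \cite[Theorem~3.9]{BB}. Averaging these over $\varrho\in(0,1)$ with weight $n\varrho^{n-1}$ gives $\pi_t$.

\subsection{The integrand and the Euler--Lagrange equation}
Fix $\mu_0\in[0,1]$. For $A,B\in\R^{m\times n}$, put
\[
V(A)=(\mu_0^2+|A|^2)^{\frac{p-2}4}A,\qquad E(A,B)=f(A)-f(B)-f'(B)\cdot(A-B).
\]
We assume throughout that $f\in C^1(\R^{m\times n})$, $f(0)=0$, and
\begin{equation}\label{H}
E(A,B)\geq c|V(A)-V(B)|^2,\qquad|f'(A)-f'(B)|\leq C(\mu_0+|A|+|B|)^{p-2}|A-B|.
\end{equation}
This covers the model case, where we take $\mu_0=0$, and all uniformly convex integrands with bounded second derivatives. It is standard, see \cite{DE}, that
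\begin{equation}\label{Vequiv}
E(A,B)\simeq|V(A)-V(B)|^2\simeq(\mu_0+|A|+|B|)^{p-2}|A-B|^2.
\end{equation}
Let $N\geq\int(1+|G|^p+|H|^p)\,\omega\,dy$ and $\Delta=\norm{V(G)-V(H)}_{2,\omega}$. Then H\"older's inequality gives
\begin{equation}\label{holder}
\begin{aligned}
&\norm{G-H}_{p,\omega}\leq CN^{\frac1p-\frac12}\Delta&&\text{if }p\leq2,\\
&\norm{G-H}_{p,\omega}\leq C\Delta^{\frac2p},\qquad\norm{f'(G)-f'(H)}_{p',\omega}\leq CN^{\frac1{p'}-\frac12}\Delta&&\text{if }p\geq2.
\end{aligned}
\end{equation}
The same holds for norms taken over a ball.

The functional \eqref{functional} has a unique minimizer $u$, by the direct method and strict convexity. For the rest of the paper,
\[
v=u-g,\qquad F=D^s_\delta u,\qquad\sigma=f'(F),\qquad U=V(F).
\]
Note that $F\in L^1\cap L^p$, so that $U\in L^2(\R^n)$. In view of \eqref{compare}, the Euler--Lagrange equation takes the form
\begin{equation}\label{EL}
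F=D^sv+P,\qquad\int\sigma\cdot D^s\varphi\,dy=\int\tilde b\cdot\varphi\,dy\quad\text{for all $\varphi\in H^{s,p}$ vanishing outside $O$.}
\end{equation}
Here $P=D^s_\delta g+k_\delta*v$ is smooth with bounded derivatives of all orders, and $\tilde b=b+\sum_j(k_\delta)_j*(\sigma e_j)$ lies in $W^{1,\infty}$. The rescaled functions
\begin{equation}\label{rescaled}
r^{-s}v_{x,r},\qquad F_{x,r},\qquad\sigma_{x,r},\qquad P_{x,r},\qquad r^s\tilde b_{x,r}
\end{equation}
satisfy \eqref{EL} for the domain $(O-x)/r$. For $r\leq1$ we have
\begin{equation}\label{Psmall}
\norm{P_{x,r}-P(x)}_{p,\omega}^p\leq C\int\min\{1,r|y|\}^p\,\omega\,dy\leq Cr^\kappa.
\end{equation}
The energy at scale $r$ is measured by
\[
N(x,r):=\int\bigl(1+|F_{x,r}|^p\bigr)\,\omega\,dy\simeq1+\norm{U_{x,r}}_{2,\omega}^2.
\]

\section{Inward translations}\label{sec:trans}

A vector $z$ with $|z|\leq1$ is called \emph{inward} for $(x,r)$ if $y-trz\notin O$ for all $y\in B(x,2r)\setminus O$ and $t\in[0,1]$. If $d(x)>3r$, all such $z$ are inward. In general, let $\nu_x$ be the inner normal at a boundary point nearest to $x$. Since $O$ is of class $C^1$, there are $r_0\in(0,1]$ and $\vartheta:(0,r_0]\to(0,\frac12]$ with $\vartheta(r)\to0$ as $r\to0$ such that
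\begin{equation}\label{cone}
|z|\leq1,\quad z\cdot\nu_x\geq\vartheta(r)|z|\qquad\Longrightarrow\qquad z\text{ is inward for }(x,r).
\end{equation}
If $O$ is of class $C^{1,\alpha}$, we can take $\vartheta(r)=Cr^\alpha$. We abbreviate $\eps_0=1/\max\{2,p\}$ and $\vartheta_*(r)=\vartheta(r)^{\eps_0}+r^{\kappa/p}$.

For $\eta\in C_c^\infty(\R^n)$ and $z\in\R^n$, define the \emph{flux}
\begin{equation}\label{ell}
\ell(\eta,z):=\int(z\cdot\nabla\eta)f(F)-\sigma\cdot T_\eta(D^sv\,z)+\eta\,\sigma\cdot(z\cdot\nabla)P+\Lambda(\eta\tilde b)\cdot(D^sv\,z)\,dy.
\end{equation}
Let $\ell_{x,r}$ be the same expression formed with the functions \eqref{rescaled}. A change of variables gives $\ell_{x,r}(\eta,z)=r^{1-n}\ell\bigl(\eta(\frac{\cdot-x}{r}),z\bigr)$.

\begin{proposition}[Translation estimates]\label{pr:key}
Let $x\in\R^n$, $r\leq r_0$, $|z|\leq1$, $\eta\in C_c^\infty(B_2)$ and $N=N(x,r)$. The following estimates hold, with constants that are independent of $x,r,z$ and depend on $\eta$ only through a $C^k$-norm.
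\begin{itemize}
\item[$(i)$] $\norm{\tau_zU_{x,r}-U_{x,r}}_{2,\omega}^2\leq C|z|N$.
\item[$(ii)$] If $z$ is inward for $(x,r)$, then
\[
\Bigl|\int\eta\,E(\tau_zF_{x,r},F_{x,r})\,dy-\ell_{x,r}(\eta,z)\Bigr|\leq C|z|^{1+\eps_0}N.
\]
\item[$(iii)$] If $z\perp\nu_x$ and $|z|\leq\frac12$, then
\[
\int_{B_1}|\tau_zU_{x,r}-U_{x,r}|^2\,dy\leq C|z|\bigl(|z|+\vartheta_*(r)\bigr)N+C|z|N^{\frac12}\norm{\tau_zU_{x,r}-U_{x,r}}_{2,\omega}.
\]
\item[$(iv)$] $\bigl|\ell_{x,r}(\eta,z)-\int\bigl[(z\cdot\nabla\eta)f(F_{x,r})-\sigma_{x,r}\cdot T_\eta(F_{x,r}z)\bigr]dy\bigr|\leq Cr^{\kappa/p}N$.
\end{itemize}
\end{proposition}

\begin{proof}
We denote the rescaled functions \eqref{rescaled} by $v,F,\sigma,P,\tilde b$ again, and set $G=D^sv$. Then $\norm{f(F)}_{1,\omega}+\norm{\sigma}_{p',\omega}^{p'}+\norm{G}_{p,\omega}^p\leq CN$.
\smallskip

\textit{Step 1: The identity.} Let $M_zG=\int_0^1(\tau_{tz}G)z\,dt$. Since $\Lambda G=\nabla v$ and $G$ is curl-free, we have $\Lambda M_zG=v-\tau_zv$ and $\nabla M_zG=G-\tau_zG$. Therefore
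\begin{equation}\label{test}
\varphi:=\eta(\tau_zv-v)=-\eta\Lambda M_zG\qquad\text{satisfies}\qquad D^s\varphi=\eta(\tau_zG-G)-T_\eta M_zG.
\end{equation}
If $z$ is inward, then $\varphi$ vanishes outside the rescaled domain and can be used in \eqref{EL}. This gives
\[
\int\eta\,\sigma\cdot(\tau_zG-G)\,dy=\int\sigma\cdot T_\eta M_zG-\Lambda(\eta\tilde b)\cdot M_zG\,dy.
\]
Inserting this into the definition of $E$, we obtain
\begin{equation}\label{identity}
\int\eta\,E(\tau_zF,F)\,dy=\int(\tau_{-z}\eta-\eta)f(F)-\sigma\cdot T_\eta M_zG-\eta\,\sigma\cdot(\tau_zP-P)+\Lambda(\eta\tilde b)\cdot M_zG\,dy.
\end{equation}
The principal part of the right-hand side is
\[
\mathcal R(z):=\int(\tau_{-z}\eta-\eta)f(F)-\sigma\cdot T_\eta M_zF\,dy,
\]
and $|\mathcal R(z)|\leq C|z|N$ by Lemma~\ref{le:comm}. To bound the remaining terms, we use \eqref{Psmall} with $T_\eta1=0$, as well as $|\nabla P|\leq Cr$ and $|\Lambda(\eta\tilde b)|\leq Cr^s\omega$. We find for inward $z$ that
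\begin{equation}\label{principal}
\Bigl|\int\eta\,E(\tau_zF,F)\,dy-\mathcal R(z)\Bigr|\leq C|z|r^{\kappa/p}N.
\end{equation}
The same three bounds, applied to \eqref{ell}, prove $(iv)$.
\smallskip

\textit{Step 2: Proof of $(i)$.} Choose $\eta\geq0$ with $\eta=1$ on $B_{3/2}$. By \eqref{H} and Step~1, $\int_{B_{3/2}}|\tau_zU-U|^2\,dy\leq C|z|N$ for inward $z$. By \eqref{cone}, any $z$ with $|z|\leq\frac18$ is the difference of the inward vectors $z+3|z|\nu_x$ and $3|z|\nu_x$. Hence
\[
\int_{B_1}|\tau_zU_{x,r}-U_{x,r}|^2\,dy\leq C|z|N(x,r)\qquad\text{for }|z|\leq\tfrac18.
\]
Replace $x$ by $x+r\xi$, multiply by $\omega(\xi)$ and integrate in $\xi$. As $\omega*\omega\leq C\omega$, this gives $(i)$ for $|z|\leq\frac18$. The general case follows by splitting $z$ into eight equal steps.
\smallskip

\textit{Step 3: Proof of $(ii)$.} From $(i)$ and \eqref{holder},
\begin{equation}\label{Fmod}
\norm{\tau_zF-F}_{p,\omega}\leq C|z|^{\eps_0}N^{1/p}.
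\end{equation}
Thus $\norm{M_zG-Gz}_{p,\omega}\leq C|z|^{1+\eps_0}N^{1/p}$. Now compare \eqref{identity} with \eqref{ell}, using Lemma~\ref{le:comm} and Taylor's formula for $\eta$ and $P$.
\smallskip

\textit{Step 4: Proof of $(iii)$.} Let $\eta$ be as in Step~2. The vectors $z_\pm=\pm z+2\vartheta(r)|z|\nu_x$ are both inward. By \eqref{Fmod} and $(i)$,
\[
|\mathcal R(z_\pm)-\mathcal R(\pm z)|+\norm{\tau_{z_+}U-\tau_zU}_{2,\omega}^2\leq C|z|\vartheta(r)^{\eps_0}N.
\]
Adding \eqref{principal} for $z_+$ and $z_-$ therefore yields
\[
c\int_{B_1}|\tau_zU-U|^2\,dy\leq\mathcal R(z)+\mathcal R(-z)+C|z|\vartheta_*(r)N.
\]
With $H=M_zF$ we have $M_{-z}F=-\tau_{-z}H$, so that
\[
\mathcal R(z)+\mathcal R(-z)\leq C|z|^2N+|I|,\qquad I:=\int\sigma\cdot T_\eta(H-\tau_{-z}H)\,dy.
\]
If $p\leq2$, Lemma~\ref{le:comm} gives $|I|\leq C|z|N^{1/p'}\norm{\tau_zF-F}_{p,\omega}$. If $p\geq2$, we use $T_\eta\tau_{-z}=\tau_{-z}T_{\tau_z\eta}$ to write
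\[
I=\int(\sigma-\tau_z\sigma)\cdot T_\eta H+\tau_z\sigma\cdot T_{\eta-\tau_z\eta}H\,dy,
\]
whence $|I|\leq C|z|N^{1/p}\norm{\tau_z\sigma-\sigma}_{p',\omega}+C|z|^2N$. In both cases, \eqref{holder} finishes the proof.
\end{proof}

\begin{corollary}[The flux measure]\label{cor:mu}
There is a finite measure $\mu\geq0$ on $\partial O$ such that
\[
\ell(\eta,z)=\int_{\partial O}\eta\;z\cdot\nu\,d\mu\qquad\text{for all $\eta\in C_c^\infty(\R^n)$ and $z\in\R^n$.}
\]
\end{corollary}

\begin{proof}
Let $z$ be inward for $(x,r)$. Applying Proposition~\ref{pr:key}\,$(ii)$ to $tz$ with $t\downarrow0$ shows that $\ell(\cdot,z)$ is nonnegative on $B(x,2r)$, and hence a measure there. Since the inward vectors span $\R^n$, we have $\ell(\eta,z)=\int\eta\,z\cdot e\,d\mu$ with a Radon measure $\mu\geq0$ and a unit vector field $e$. If $x\notin\partial O$ and $r$ is small, both $z$ and $-z$ are inward, so $\mu$ is supported on $\partial O$. If $x\in\partial O$, then \eqref{cone} forces $|e-\nu(x)|\leq C\vartheta(r)$ $\mu$-a.e.\ in $B(x,2r)$. Letting $r\to0$ gives $e=\nu$.
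\end{proof}

\section{Regularity up to the boundary}\label{sec:reg}

Our first application of Proposition~\ref{pr:key} is a Morrey estimate. It is obtained by blow-up from a Liouville property, following the scheme used for nonlocal equations in \cite{Ser}.

\begin{theorem}[Global regularity]\label{th:reg}
Let $m\geq1$, let $f$ satisfy \eqref{H}, and let $O$ be of class $C^1$. For every $\gamma>n-2$, there is $C>0$ such that the minimizer of \eqref{functional} satisfies
\[
\fint_{B(x,r)}|D^s_\delta u|^p\,dy\leq Cr^{-\gamma}\qquad\text{for all $x\in\R^n$ and $r\in(0,1]$.}
\]
Moreover, $u\in C^{0,t}(\R^n;\R^m)$ for $0<t<s-\frac{n-2}p$, and $D^s_\delta u\in L^q(\R^n;\R^{m\times n})$ for all $q\in[p,\infty)$ with $(n-2)q<(n-1)p$.
\end{theorem}

\begin{proof}
We may assume that $\gamma<n$.
\smallskip

\textit{Step 1: Blow-up.} Since $U\in L^2$, the quantity
\[
\Phi(\rho)=\sup_{x\in\R^n,\ r\geq\rho}r^\gamma\fint_{B(x,r)}|U|^2\,dy
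\]
is finite for $\rho>0$. Suppose that it is unbounded as $\rho\to0$. Pick $x_j$ and $r_j\geq1/j$ such that $\lambda_j^2:=\fint_{B(x_j,r_j)}|U|^2\,dy$ satisfies $r_j^\gamma\lambda_j^2\geq\frac12\Phi(1/j)$. Then $r_j\to0$ and $\lambda_j\to\infty$. The functions $W_j=U_{x_j,r_j}/\lambda_j$ obey
\begin{equation}\label{growthW}
\fint_{B_1}|W_j|^2\,dy=1,\qquad\fint_{B_R}|W_j|^2\,dy\leq2R^{-\gamma}\quad\text{for }R\geq1.
\end{equation}
In particular, $\limsup_j\lambda_j^{-2}N(x_j,Rr_j)\leq CR^{-\gamma}$. By Proposition~\ref{pr:key}\,$(i)$, the Kolmogorov--Riesz theorem and the tail bound in \eqref{growthW}, a subsequence of $\{W_j\}_j$ converges in $L^2_\omega$. Its limit $W$ again satisfies \eqref{growthW}. After a rotation, we may assume that $\nu_{x_j}\to e_n$.
\smallskip

\textit{Step 2: The limit vanishes.} For $z\in\R^n$ and $R\geq1+2|z|$, set $\Psi_z(R)=\fint_{B_R}|\tau_zW-W|^2\,dy$. We apply Proposition~\ref{pr:key} at $(x_j,Rr_j)$ with vectors converging to $z/R$ and pass to the limit. Part $(i)$ gives
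\begin{equation}\label{L1}
\Psi_z(R)\leq C_zR^{-1-\gamma},
\end{equation}
and for $z\perp e_n$, part $(iii)$ gives
\[
\Psi_z(R)\leq C_zR^{-2-\gamma}+C_zR^{-1-\gamma/2}\Bigl(\sum_{k\geq0}2^{-k\kappa}\Psi_z(2^kR)\Bigr)^{1/2}.
\]
The last inequality improves a bound $\Psi_z(R)\leq CR^{-a-\gamma}$ with $a\in[1,2)$ to the same bound with $1+a/2$ in place of $a$. Starting from \eqref{L1}, finitely many iterations lead to $a+\gamma>n$. Letting $R\to\infty$ shows that $\tau_zW=W$. Hence $W$ is a function of $y_n$ alone.

Now \eqref{L1} with $z=he_n$ says that $\int_{-R/2}^{R/2}|W(t-h)-W(t)|^2\,dt\leq C_hR^{-\gamma}$. As $\gamma>0$, the function $W$ is constant, which contradicts \eqref{growthW}. Thus $\Phi$ is bounded, and $N(x,r)\leq Cr^{-\gamma}$ for $r\leq1$.
\smallskip

\textit{Step 3: Consequences.} Lemma~\ref{le:poinc}, applied to $r^{-s}v_{x,r}$, bounds the mean oscillation of $v$ on $B(x,r)$ by $Cr^{s-\gamma/p}$. Campanato's criterion gives the H\"older continuity.

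Let $\psi_r$ be a standard mollifier at scale $r$. The function $U*(\psi_r-\psi_{2r})$ is bounded by $Cr^{-\gamma/2}$. By Proposition~\ref{pr:key}\,$(i)$ at scale $r_0$, its $L^2$-norm on any fixed ball is at most $Cr^{1/2}$. Interpolating and summing over dyadic $r$, we find $U\in L^a_{\rm loc}$ for $a<2+2/\gamma$. Together with the decay of $F$ at infinity, this is the asserted integrability.
\end{proof}

\section{The density of the flux measure}\label{sec:flux}

From now on we are in the model case, and $O$ is of class $C^{1,\alpha}$ with $\alpha\in(0,1]$. Given $x\in\partial O$, we write $y=(y',y_n)$ in orthonormal coordinates with $e_n=\nu(x)$. Let $\mathcal Z=\{|y'|<2,\ |y_n|<2\}\subset B_3$. The deviation of $U$ from a one-dimensional function at scale $r$ is measured by
\[
\beta(x,r)^2:=\int_{\mathcal Z}|U_{x,r}(y)-W^{x,r}(y_n)|^2\,dy,\qquad W^{x,r}(t):=\fint_{|y'|<2}U_{x,r}(y',t)\,dy'.
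\]

\begin{lemma}\label{le:avg}
There is $\eps>0$ such that, for all small $r$ and every $a>0$,
\[
\int_{\partial O}N(x,r)\,d\Hn(x)\leq C_ar^{-a}\qquad\text{and}\qquad\int_{\partial O}\beta(x,r)^2\,d\Hn(x)\leq Cr^\eps.
\]
\end{lemma}

\begin{proof}
Let $a\in(0,1)$. Proposition~\ref{pr:key}\,$(i)$ at scale $r_0$ implies $U\in H^{(1-a)/2,2}_{\rm loc}$. As this order is below $\frac12$, the fractional Hardy inequality \cite[Theorems~1.4.2.4 and~1.4.4.4]{Gri} applies on both sides of $\partial O$ and gives $\int d^{a-1}|U|^2\,dy<\infty$. The first estimate follows by Fubini's theorem from
\[
\int_{\partial O}r^{-n}\omega\Bigl(\frac{y-x}r\Bigr)\,d\Hn(x)\leq\frac{C}{r+d(y)}\leq Cr^{-a}d(y)^{a-1}.
\]

For the second one, let $\rho=\sqrt r$, $x_0\in\partial O$ and $x\in\partial O\cap B(x_0,\rho/2)$. By Jensen's inequality, $\beta(x,r)^2$ is controlled by the integral of $\int_{B_3}|\tau_zU_{x,r}-U_{x,r}|^2\,dy$ over $z\perp\nu(x)$ with $|z|\leq4$. The plane $\nu(x)^\perp$ can be rotated onto $\nu(x_0)^\perp$ while moving these $z$ by at most $C\rho^\alpha$. Hence, by Proposition~\ref{pr:key}\,$(i)$,
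\[
\beta(x,r)^2\leq C\rho^\alpha N(x,r)+C\int_{\{z\perp\nu(x_0),\,|z|\leq4\}}\int_{B_3}|\tau_zU_{x,r}-U_{x,r}|^2\,dy\,dz.
\]
Fix $z$ and integrate the inner integral over $x\in\partial O\cap B(x_0,\rho/2)$. By Fubini's theorem, the result is at most
\begin{align*}
\frac Cr\int_{B(x_0,\rho)}|\tau_{rz}U-U|^2\,dy&=C\rho^{n-2}\int_{B_1}|\tau_{\rho z}U_{x_0,\rho}-U_{x_0,\rho}|^2\,dy\\
&\leq C\rho^{n-1}\bigl(\rho^{1/2}+\vartheta_*(\rho)\bigr)N(x_0,\rho),
\end{align*}
where the inequality uses Proposition~\ref{pr:key}\,$(iii)$ and $(i)$. Now integrate over $x_0\in\partial O$, divide by $\rho^{n-1}$, and apply the first estimate with $a$ small.
\end{proof}

Fix an even function $\chi\in C_c^\infty((-1,1);[0,1])$ with $\chi=1$ on $[-\frac12,\frac12]$. Put $\eta_x(y)=c_\chi\,\chi(|y'|)\chi(y_n)$, where $c_\chi$ is such that $\int_{\R^{n-1}}\eta_x(y',0)\,dy'=1$.

\begin{proposition}[Structure at typical boundary points]\label{pr:good}
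It holds that $\mu=J\,\Hn$ with some $J\in L^1(\partial O)$. Moreover, there is $\eps>0$ such that $\Hn$-a.e.\ $x\in\partial O$ has the following properties, with constants that may depend on $x$.
\begin{itemize}
\item[$(i)$] $N(x,\rho)\leq C_a\rho^{-a}$ for all $a>0$ and $\rho\leq1$.
\item[$(ii)$] $\ell_{x,\rho}(\eta_x,\nu(x))\to J(x)$ as $\rho\to0$.
\item[$(iii)$] For every $R\geq1$, all sufficiently small $\rho$ and all $|z|\leq R$,
\[
\int_{B_R}|\tau_zU_{x,\rho}-U_{x,\rho}|^2\,dy\leq CR^{n-1}J(x)\,|z\cdot\nu(x)|+C_R\,\rho^\eps.
\]
\end{itemize}
\end{proposition}

\begin{proof}
\textit{Step 1: Convergence of the averaged flux.} By Corollary~\ref{cor:mu},
\[
j(x,r):=\ell_{x,r}(\eta_x,\nu(x))=r^{1-n}\int_{\partial O}\eta_x\Bigl(\frac{y-x}r\Bigr)\,\nu(x)\cdot\nu(y)\,d\mu(y).
\]
Fubini's theorem and the $C^1$-regularity of $\partial O$ show that $j(\cdot,r)\,\Hn$ converges weakly$^*$ to $\mu$ as $r\to0$. For small $r$, the rescaled boundary meets $B_2$ only inside $\{|y_n|<\frac14\}$. Therefore
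\[
j(x,r)-j(x,r/2)=\ell_{x,r}(\zeta,\nu(x)),\qquad\zeta(y)=c_\chi\bigl(\chi(|y'|)-2^{n-1}\chi(2|y'|)\bigr)\chi(y_n).
\]
The function $\zeta$ has mean zero on every hyperplane $\{y_n=t\}$. With $H(y)=V^{-1}(W^{x,r}(y_n))$, we thus have $\int\zeta\,E(\tau_{he_n}H,H)\,dy=0$ for $h\in(0,1]$.

As a function of $(V(A),V(B))$, the quantity $E(A,B)$ is homogeneous of degree two and locally H\"older continuous with exponent $\varsigma=\min\{2/p,2/p'\}$. Hence Proposition~\ref{pr:key}\,$(ii)$ with $z=he_n$ and H\"older's inequality give
\[
|j(x,r)-j(x,r/2)|\leq Ch^{\eps_0}N(x,r)+Ch^{-1}N(x,r)^{1-\varsigma/2}\beta(x,r)^\varsigma.
\]
We integrate over $\partial O$, use Lemma~\ref{le:avg}, and choose for $h$ a small positive power of $r$. This yields $\norm{j(\cdot,r)-j(\cdot,r/2)}_{L^1(\partial O)}\leq Cr^\eps$. So $j(\cdot,2^{-k})$ converges in $L^1(\partial O)$ at a geometric rate. Its limit $J$ satisfies $\mu=J\,\Hn$.
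\smallskip

\textit{Step 2: Choice of the points.} Summing these integral bounds and those of Lemma~\ref{le:avg} over $r=2^{-k}$ with geometric weights, we find for a.e.\ $x$ that
\begin{equation}\label{dyadic}
N(x,r)\leq C_ar^{-a}\ \text{ for all }a>0,\qquad\beta(x,r)+|j(x,r)-J(x)|\leq Cr^\eps
\end{equation}
for all small dyadic $r$. This implies $(i)$. Property $(ii)$ holds at every Lebesgue point of $J$.
\smallskip

\textit{Step 3: Proof of $(iii)$.} Let $r$ be small and dyadic, and omit the argument $(x,r)$ from $N,\beta,j$ and $W$. Proposition~\ref{pr:key}\,$(ii)$ with $\eta_x$ and $z=he_n$, together with \eqref{H}, gives
\[
\int_{-1/2}^{1/2}|W(t-h)-W(t)|^2\,dt\leq Ch\bigl(j+h^{\eps_0}N\bigr)+C\beta^2\qquad\text{for }0\leq h\leq1.
\]
If $\rho=\lambda r$ with $\lambda R\leq\frac14$ and $|z|\leq R$, it follows that
\begin{align*}
\int_{B_R}|\tau_zU_{x,\rho}-U_{x,\rho}|^2\,dy&\leq C\lambda^{-n}\beta^2+\frac{CR^{n-1}}\lambda\int_{-1/2}^{1/2}\bigl|W(t-\lambda|z_n|)-W(t)\bigr|^2\,dt\\
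&\leq CR^{n-1}j\,|z_n|+C_R\bigl(\lambda^{\eps_0}N+\lambda^{-n}\beta^2\bigr).
\end{align*}
Given $\rho$, choose $r$ so that $\lambda\simeq r^{\eps/n}$, with $\eps$ from \eqref{dyadic}. Then the last bracket and $|j-J(x)|$ are bounded by a positive power of $\rho$.
\end{proof}

\section{The boundary law}\label{sec:law}

We come to the main result. Recall the constant $K$ from \eqref{K}.

\begin{theorem}[Logarithmic boundary law]\label{th:law}
Let $n\geq2$, $s\in(0,1)$, $p\in(1,\infty)$ and $\delta\in(0,\infty]$. Let $O$ be of class $C^{1,\alpha}$, and let $u$ minimize \eqref{functional} with $m=1$ and $f=\frac1p|\cdot|^p$. Then there is $\Theta\in L^p(\partial O)$ such that, for $\Hn$-a.e.\ $x\in\partial O$ and as $r\to0$,
\begin{align}
\frac{(u-g)(x+ry)}{r^s\,|\log r|^{\frac2p-1}}&\to\Theta(x)\,\bigl(y\cdot\nu(x)\bigr)_+^s&&\text{in }L^1_{\rm loc}(\R^n),\label{law1}\\
\frac{D^s_\delta u(x+ry)}{|\log r|^{\frac2p}}&\to K\,\Theta(x)\,\nu(x)&&\text{in }L^p_{\rm loc}(\R^n;\R^n),\label{law2}
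\end{align}
as functions of $y$. The density of the flux measure is
\begin{equation}\label{JTheta}
J=\frac{p-1}2\,\Gamma(1+s)^2K^{p-2}\,|\Theta|^p.
\end{equation}
\end{theorem}

The proof linearizes around large gradients, so we first solve the linear problem on the half-line. We use the Wiener--Hopf factorization that underlies the linear theory in \cite{Gru}. The resulting profile, a logarithm plus a jump, is the analogue of the one found for $(-\Delta)^{s/2}u$ in \cite{RS2}. Set
\[
c_s:=\frac{\cos(\pi s/2)}\pi,\qquad a_*(t):=-c_s\log|t|+\frac{\sin(\pi s/2)}2\sgn t.
\]

\begin{lemma}[The linear profile]\label{le:linear}
Let $a\in L^2_{\rm loc}(\R)$ satisfy $\fint_{-R}^R|a|^2\,dt\leq C\log^2(2R)$ for $R\geq1$ and $\norm{\tau_ha-a}_{L^2(\R)}^2\leq C|h|$ for $h\in\R$. Assume that $\Lambda a=0$ in $(-\infty,0)$ and $D^sa=0$ in $(0,\infty)$. Then $a-c_*a_*$ is constant for some $c_*\in\R$, and $\Lambda a=c_*\,t_+^{s-1}/\Gamma(s)$. Moreover, regarding $a$ as the function $y\mapsto a(y_n)$ on $\R^n$, we have for all $\eta\in C_c^\infty(\R^n)$ that
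\begin{equation}\label{linflux}
\int\frac12\,\partial_n\eta\,a^2-a\,e_n\cdot T_\eta a\,dy=\frac{c_*^2}2\int_{\R^{n-1}}\eta(y',0)\,dy'.
\end{equation}
\end{lemma}

\begin{proof}
By Plancherel's theorem, $\widehat a$ is a function on $\R\setminus\{0\}$ with $\int_{\{\varrho<|\xi|<2\varrho\}}|\widehat a|^2\,d\xi\leq C/\varrho$. Consider the symbol
\[
\mathfrak m(\xi):=|\xi|\,e^{i\frac{\pi s}2\sgn\xi}=(i\xi)^s\cdot|\xi|^{1-s}=(-i\xi)^{1-s}\cdot i\xi|\xi|^{s-1}.
\]
The function $\mathfrak m\widehat a$ has bounded quadratic means on dyadic intervals. It is therefore the Fourier transform of a tempered distribution $Y$.

Let $h>0$ and $a_h=\tau_ha-a\in L^2$. Then $\Lambda a_h$ is supported in $[0,\infty)$ and $D^sa_h$ in $(-\infty,h]$. By the Paley--Wiener theorem, the multiplier $(i\xi)^s$ preserves supports in right half-lines, and $(-i\xi)^{1-s}$ preserves supports in left half-lines. The two factorizations of $\mathfrak m$ thus show that $\tau_hY-Y$ is supported in $[0,h]$. Consequently $Y'$ is supported at the origin, and $\xi\,\mathfrak m\widehat a$ is a polynomial. The bound on the means forces $\mathfrak m\widehat a$ to be a constant $c_*$.

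Since $\widehat{a_*}=1/\mathfrak m$ on $\R\setminus\{0\}$, the function $a-c_*a_*$ is a polynomial, and by the growth bound it is constant. The Fourier transforms of $\Lambda a_*$ and $t_+^{s-1}/\Gamma(s)$ both equal $(i\xi)^{-s}$ away from the origin. Both distributions are homogeneous of degree $s-1$, so they coincide.

For \eqref{linflux}, let $G=ae_n$ and $v_*=c_*(y_n)_+^s/\Gamma(1+s)$, so that $\Lambda G=\nabla v_*$. For $z=he_n$ with $h>0$, formula \eqref{test} holds for $\varphi=\eta(\tau_zv_*-v_*)$ and shows that $\varphi\in H^{s,2}$. This function has compact support in $\{y_n\geq0\}$. Translating it upwards and mollifying, we deduce from $D^sa=0$ in $(0,\infty)$ that $\int G\cdot D^s\varphi\,dy=0$. As in \eqref{identity}, this means
\[
\frac12\int\eta\,|\tau_za-a|^2\,dy=\int\frac12(\tau_{-z}\eta-\eta)\,a^2-G\cdot T_\eta M_zG\,dy.
\]
Divide by $h$ and let $h\to0$. By Lemma~\ref{le:comm}, the right-hand side tends to the left-hand side of \eqref{linflux}. For the other side, observe that $a_*(ht-h)-a_*(ht)=a_*(t-1)-a_*(t)$ and
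\[
\norm{\tau_1a_*-a_*}^2_{L^2(\R)}=\frac1{2\pi}\int_\R\frac{|e^{-i\xi}-1|^2}{\xi^2}\,d\xi=1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:law}]
Fix a point as in Proposition~\ref{pr:good}. We may assume that it is the origin and that $\nu(0)=e_n$. We write $F_r=F(r\,\cdot)$, and similarly for other functions, as well as $\eta=\eta_0$, $J=J(0)$ and $L=\log(1/r)$. Fix $\psi\in C_c^\infty(B_1)$ with $\psi\geq0$ and $\int\psi\,dy=1$. The mean gradient at scale $r$ and its derivative with respect to $L$ are
\begin{equation}\label{Adot}
A(L):=\int\psi\,F_r\,dy,\qquad\dot A(L)=\int\Div(\psi y)\,F_r\,dy.
\end{equation}

\textit{Step 1: Oscillation bounds and compactness.} By Proposition~\ref{pr:good}\,$(iii)$ and $U\in L^2$, the mean square oscillation of $U$ on $B_r$ is at most $C(J+\min\{1,r\}^\eps)$ for every $r>0$. In this bound, the mean value $V(B)$ of $U$ can be replaced by $V(A(L))$. This follows from \eqref{Vequiv} and Jensen's inequality for the convex function $E(\cdot,B)$. Telescoping over dyadic radii yields
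\begin{equation}\label{osc}
\fint_{B_R}|U_r-V(A(L))|^2\,dy\leq C\bigl(J+\min\{1,Rr\}^\eps\bigr)\log^2(2R)\qquad\text{for }R\geq1.
\end{equation}
In particular, $|V(A(L))|\leq C(1+L)$ for $L\geq0$.

By \eqref{osc}, Proposition~\ref{pr:good}\,$(iii)$ and the Kolmogorov--Riesz theorem, every sequence $r\to0$ has a subsequence along which $U_r-V(A(L))$ converges in $L^2_\omega$. The limit $\widetilde U$ depends on $y_n$ alone and satisfies
\begin{equation}\label{limitU}
\norm{\tau_h\widetilde U-\widetilde U}^2_{L^2(\R)}\leq C|h|,\qquad\fint_{-R}^R|\widetilde U|^2\,dt\leq C\log^2(2R).
\end{equation}

\textit{Step 2: The case $J=0$.} Here the oscillations are summable over dyadic scales, so $A$ is bounded. From \eqref{osc}, \eqref{holder} and \eqref{Psmall}, the field $D^s(r^{-s}v_r)=F_r-P_r$ is within $Cr^\eps$ of a constant in $L^1_\omega$. Since $v_r$ vanishes on a fixed ball for small $r$, Lemma~\ref{le:poinc} gives $\norm{v_r}_{L^1(B_R)}\leq C_Rr^{s+\eps}$. Thus \eqref{law1}--\eqref{JTheta} hold with $\Theta(0)=0$. From now on, let $J>0$.
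\smallskip

\textit{Step 3: The tangential part of $A$ is bounded.} Let $i<n$. As $F$ is curl-free, \eqref{Adot} can be rewritten as
\[
\dot A_i(L)=\int\partial_i(\psi y)\cdot F_r\,dy.
\]
This integral does not change if we subtract from $F_r$ its average over $|y'|<1$. By Proposition~\ref{pr:good}\,$(i)$, $(iii)$ and \eqref{holder}, the difference has norm at most $Cr^\eps$ in $L^1(B_1)$. Hence $|\dot A_i(L)|\leq Ce^{-\eps L}$ for $L\geq0$.
\smallskip

\textit{Step 4: The normal part of $A$ is unbounded.} For $G\in L^p_\omega$, set
\[
\mathcal J(G):=\int\partial_n\eta\,f(G)-f'(G)\cdot T_\eta(G\cdot e_n)\,dy.
\]
By Lemma~\ref{le:comm}, $\mathcal J$ is continuous on $L^p_\omega$ and vanishes on constants. Propositions~\ref{pr:key}\,$(iv)$ and~\ref{pr:good}\,$(i)$, $(ii)$ give the conservation law
\begin{equation}\label{conserved}
\lim_{r\to0}\mathcal J(F_r)=J.
\end{equation}

Suppose that $A$ is bounded. Then the means of $|F|^p$ over all balls $B_r$ are bounded. By Step~1, the set $\mathcal T$ of $L^p_\omega$-limits of $F_r$ as $r\to0$ is nonempty. It is also closed, bounded and invariant under dilations, and $\mathcal J=J>0$ on $\mathcal T$. We reach a contradiction by finding a constant in $\mathcal T$.

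Any $G\in\mathcal T$ is curl-free and depends only on $y_n$, so $G=(A',a(y_n))$ with a constant $A'\in\R^{n-1}$. The last component of $f'(G)$ is $S(a)$, where $S(t)=(|A'|^2+t^2)^{(p-2)/2}t$ is an increasing homeomorphism of $\R$. We have $\Lambda(F_r-P_r)=\nabla(r^{-s}v_r)=0$ outside $\overline O/r$. Passing to the limit in this equation and in the rescaled form of \eqref{EL}, we obtain
\begin{equation}\label{limiteq}
\Lambda a=0\quad\text{in }\{y_n<0\},\qquad D^s(S(a))=0\quad\text{in }\{y_n>0\}.
\end{equation}
Differentiating the second equation gives $(-\Delta)^{(1+s)/2}S(a)=0$ in $\{y_n>0\}$.

Now apply \eqref{mvp} on $B(te_n,|t|/2)$, to $a$ if $t<0$ and to $S(a)$ if $t>0$. Since all dilates of $G$ lie in the bounded set $\mathcal T$, the function $a$ is bounded and continuous on $\R\setminus\{0\}$. Let $M=\sup a$, and choose $t_k$ of one sign with $a(t_k)\to M$. If $t_k<0$, then \eqref{mvp} for the nonnegative function $M-a$ shows that $a(|t_k|\,\cdot)\to M$ locally in measure. If $t_k>0$, the same follows from \eqref{mvp} for $S(M)-S(a)$. By dominated convergence, $G(|t_k|\,\cdot)\to(A',M)$ in $L^p_\omega$. So $\mathcal T$ contains a constant, as claimed.
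\smallskip

\textit{Step 5: Linearization.} Let $L_k\geq0$ be any sequence such that $A^k:=A(L_k)$ satisfies $|A^k|\to\infty$. Then $r_k=e^{-L_k}\to0$. Set $\lambda_k=|A^k|^{(p-2)/2}$ and
\[
\widetilde U_k=U_{r_k}-V(A^k),\qquad\widetilde F_k=\lambda_k(F_{r_k}-A^k),\qquad\widetilde\sigma_k=\lambda_k^{-1}\bigl(\sigma_{r_k}-f'(A^k)\bigr).
\]
By Steps~1 and~3, we may pass to a subsequence such that $\widetilde U_k\to\widetilde U$ in $L^2_\omega$ and a.e., and $A^k/|A^k|\to e\in\{\pm e_n\}$. Homogeneity and Taylor expansion at $e$ give, almost everywhere,
\[
\widetilde F_k\to\widetilde F:=V'(e)^{-1}\widetilde U,\qquad\widetilde\sigma_k\to\widetilde\sigma:=f''(e)\widetilde F,\qquad E(F_{r_k},A^k)\to\tfrac12\widetilde\sigma\cdot\widetilde F.
\]
Let $\Sigma_k=\{|F_{r_k}-A^k|>|A^k|/2\}$. It follows from \eqref{H} and \eqref{Vequiv} that
\begin{equation}\label{split}
\begin{aligned}
|\widetilde F_k|+|\widetilde\sigma_k|&\leq C|\widetilde U_k|&&\text{on }\Sigma_k^c,\\
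|A^k|^p+|A^k|^{p/2}\bigl(|\widetilde F_k|+|\widetilde\sigma_k|\bigr)+|\lambda_k^{-1}\widetilde F_k|^p+|\lambda_k\widetilde\sigma_k|^{p'}&\leq C|\widetilde U_k|^2&&\text{on }\Sigma_k.
\end{aligned}
\end{equation}
Thus $\int_{\Sigma_k}\omega\,dy\to0$, and hence $\int_{\Sigma_k}|\widetilde U_k|^2\omega\,dy\to0$. By \eqref{split} and \eqref{Vequiv}, the three pointwise limits above hold also in $L^1_\omega$.

The field $\widetilde F$ is curl-free, depends only on $y_n$, and satisfies $\int\psi\widetilde F\,dy=0$. Therefore $\widetilde F=a(y_n)e_n$ and $\widetilde\sigma=(p-1)a(y_n)e_n$. The factors $\lambda_k^{\pm1}$ grow at most like a power of $L_k$, whereas the contributions of $P$ and $\tilde b$ to the rescaled equations are of order $r_k^\eps$. As in \eqref{limiteq}, we obtain $\Lambda a=0$ in $(-\infty,0)$ and $D^sa=0$ in $(0,\infty)$. In view of \eqref{limitU}, Lemma~\ref{le:linear} shows that $a-c_*a_*$ is constant for some $c_*\in\R$. Since $-t\,a_*'(t)=c_s$, we infer from \eqref{Adot} that
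\begin{equation}\label{ode}
\lambda_k\dot A_n(L_k)\to c_s\,c_*.
\end{equation}

The functions $\lambda_kr_k^{-s}v_{r_k}$ vanish on a fixed ball. Up to additive constants, their fractional gradients converge to $ae_n$ in $L^1_\omega$. By Lemma~\ref{le:poinc}, they form a Cauchy sequence in $L^1_{\rm loc}$, and the gradient of the limit is $(\Lambda a)e_n$. Hence
\begin{equation}\label{vlimit}
\lambda_kr_k^{-s}v_{r_k}\to\frac{c_*}{\Gamma(1+s)}\,(y_n)_+^s\qquad\text{in }L^1_{\rm loc}(\R^n).
\end{equation}

\textit{Step 6: The flux determines $|c_*|$.} For curl-free $G$, Lemma~\ref{le:comm} gives
\[
\int T_\eta(G\cdot e_n)\,dy=\int(G\cdot e_n)\nabla\eta\,dy=\int\partial_n\eta\,G\,dy.
\]
Together with $T_\eta1=0$, this lets us subtract the tangent plane of $f$ at $A^k$ in the definition of $\mathcal J$:
\[
\mathcal J(F_{r_k})=\int\partial_n\eta\,E(F_{r_k},A^k)\,dy-\int\widetilde\sigma_k\cdot T_\eta(\widetilde F_k\cdot e_n)\,dy.
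\]
The first integral converges by Step~5. For the second, assume first that $p\geq2$. Then $|\widetilde F_k|^2+|\lambda_k^{-1}\widetilde F_k|^p\leq C|\widetilde U_k|^2$ on all of $\R^n$. Consequently $\widetilde F_k\to\widetilde F$ and $1_{\Sigma_k^c}\widetilde\sigma_k\to\widetilde\sigma$ in $L^2_\omega$, so the integral over $\Sigma_k^c$ converges by Lemma~\ref{le:comm} with $q=2$. By the same lemma with $q=p$ and by \eqref{split}, the integral over $\Sigma_k$ is bounded in modulus by
\[
C\norm{1_{\Sigma_k}\lambda_k\widetilde\sigma_k}_{p',\omega}\,\norm{\lambda_k^{-1}\widetilde F_k}_{p,\omega}\to0.
\]
If $p\leq2$, then $|\widetilde\sigma_k|^2+|\lambda_k\widetilde\sigma_k|^{p'}\leq C|\widetilde U_k|^2$ on all of $\R^n$, and we argue in the same way with the splitting $\widetilde F_k=1_{\Sigma_k^c}\widetilde F_k+1_{\Sigma_k}\widetilde F_k$. In both cases, \eqref{conserved} and \eqref{linflux} yield
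\begin{equation}\label{Jc}
J=(p-1)\int\frac12\,\partial_n\eta\,a^2-a\,e_n\cdot T_\eta a\,dy=\frac{p-1}2\,c_*^2.
\end{equation}

\textit{Step 7: Integration across scales.} By \eqref{ode}, \eqref{Jc} and $J>0$, there is $M>0$ such that $\dot A_n(L)\neq0$ whenever $L\geq0$ and $|A_n(L)|\geq M$. So $|A_n|$ has no local maximum in $(0,\infty)$ with value at least $M$. Being unbounded by Steps~3 and~4, it is eventually increasing and tends to infinity.

Hence Steps~5 and~6 apply to every sequence $L_k\to\infty$. By \eqref{ode}, the constant $c_*$ has the eventual sign of $A_n$, so by \eqref{Jc} it does not depend on the subsequence. Thus \eqref{ode} and \eqref{vlimit} hold as $L\to\infty$. Integrating $|A_n|^{(p-2)/2}\dot A_n\to c_sc_*$, we obtain
\[
L^{-2/p}A(L)\to A_\infty e_n,\qquad\text{where}\quad|A_\infty|^{p/2}=\frac p2\,c_s|c_*|,\quad\sgn A_\infty=\sgn c_*.
\]
Define $\Theta(0)=A_\infty/K$, and note that $K=\frac p2c_s\Gamma(1+s)$. Then \eqref{law2} follows from \eqref{osc}. Next, \eqref{law1} follows from \eqref{vlimit}, because $|A(L)|^{(p-2)/2}L^{2/p-1}\to|A_\infty|^{(p-2)/2}$ and
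\[
\frac{c_*\,|A_\infty|^{1-p/2}}{\Gamma(1+s)}=\frac{2A_\infty}{p\,c_s\Gamma(1+s)}=\Theta(0).
\]
Finally, $|c_*|=\Gamma(1+s)K^{-1}|K\Theta(0)|^{p/2}$, which turns \eqref{Jc} into \eqref{JTheta}. The function $\Theta$ is measurable by \eqref{law2}, and it lies in $L^p(\partial O)$ because $J\in L^1(\partial O)$.
\end{proof}

\section{The Pohozaev identity and its consequences}\label{sec:poho}

To see that $\Theta$ does not vanish in general, we evaluate the flux on the generator of dilations. The failure of scale invariance for a finite horizon is recorded by the kernel
\[
Z_\delta(x):=c_{n,s}\,\bigl(x\cdot\nabla w_\delta(x)\bigr)\frac{x}{|x|^{n+s+1}},
\]
which is smooth and compactly supported, and vanishes for $\delta=\infty$.

\begin{theorem}[Pohozaev identity]\label{th:poho}
In the setting of Theorem~\ref{th:law}, let $g=0$. Then, with $\nu$ the inner normal,
\begin{multline*}
-\frac{p-1}2\,\Gamma(1+s)^2K^{p-2}\int_{\partial O}|\Theta|^p\,x\cdot\nu\,d\Hn\\
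=\int_O\Bigl(\Bigl(n+s-\frac np\Bigr)b+x\cdot\nabla b\Bigr)u\,dx+\int|D^s_\delta u|^{p-2}D^s_\delta u\cdot(Z_\delta*u)\,dx.
\end{multline*}
\end{theorem}

\begin{proof}
Let $X\in C_c^\infty(\R^n;\R^n)$ and sum $\ell(X_i,e_i)$ over $i$. Since $\Lambda D^su=\nabla u$, we have
\begin{gather*}
\sum_iT_{X_i}(D^su\cdot e_i)=D^s(X\cdot\nabla u)-(X\cdot\nabla)D^su,\\
\sum_i\int\Lambda(X_i\tilde b)\,D^su\cdot e_i\,dx=-\int u\Div(\tilde bX)\,dx.
\end{gather*}
The part of the last integral that comes from $\tilde b-b$ equals $-\int\sigma\cdot\bigl(k_\delta*(X\cdot\nabla u)\bigr)\,dx$, as $k_\delta$ is odd. Corollary~\ref{cor:mu} and Proposition~\ref{pr:good} therefore give
\begin{equation}\label{general}
\int_{\partial O}J\,X\cdot\nu\,d\Hn=\int f(F)\Div X-\sigma\cdot\bigl[D^s_\delta(X\cdot\nabla u)-(X\cdot\nabla)F\bigr]-u\Div(bX)\,dx.
\end{equation}
The homogeneity of $D^s$ and the relation $(x\cdot\nabla)k_\delta=-(n+s)k_\delta-Z_\delta$ imply
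\[
D^s_\delta(x\cdot\nabla u)=(x\cdot\nabla)F+sF+Z_\delta*u
\]
in the sense of distributions. Take $X(x)=\chi(|x|/R)\,x$ with $R$ large. The square bracket in \eqref{general} then equals $sF+Z_\delta*u+((x-X)\cdot\nabla)F$. Since $|F|+|x||\nabla F|\leq C|x|^{-n-s}$ near infinity, letting $R\to\infty$ gives
\[
\int_{\partial O}J\,x\cdot\nu\,d\Hn=\int\Bigl(\frac np-s\Bigr)|F|^p-\sigma\cdot(Z_\delta*u)-(nb+x\cdot\nabla b)\,u\,dx.
\]
Testing the Euler--Lagrange equation with $u$ shows that $\int|F|^p\,dx=\int bu\,dx$. It remains to insert \eqref{JTheta}.
\end{proof}

\begin{corollary}[Failure of $C^s$-regularity and of the Hopf lemma]\label{cor:fail}
In the setting of Theorem~\ref{th:law}, the following hold.
\begin{itemize}
\item[$(i)$] Let $g=0$ and $b=1$. Assume that $\delta=\infty$, or that $O\subset B_1$ has sufficiently small measure. Then $\Theta\neq0$ on a subset of $\partial O$ of positive measure. Consequently, $D^s_\delta u$ is unbounded, $u\notin C^{0,t}(\R^n)$ for $t>s$, and $u\notin C^{0,s}(\R^n)$ if $p<2$. If $O$ is moreover a ball, then $\Theta$ is a nonzero constant, and \eqref{law1}, \eqref{law2} hold at every boundary point.
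\item[$(ii)$] If $p>2$, then for arbitrary $g$ and $b$, there is no neighborhood $D$ of a boundary point such that $|u-g|\geq c\,d^s$ a.e.\ in $D\cap O$ with $c>0$.
\end{itemize}
\end{corollary}

\begin{proof}
In $(i)$ we have $F\neq0$, and the first term on the right-hand side of the Pohozaev identity equals $(n+s-\frac np)\norm{F}_{L^p}^p>0$. The second term vanishes for $\delta=\infty$. For $\delta<\infty$ and $O\subset B_1$, the Poincar\'e inequality $\norm{u}_{L^p}\leq C\norm{D^s_\delta u}_{L^p}$ of \cite[Theorem~3.8]{CKS} bounds its modulus by
\[
\norm{F}_{L^p}^{p-1}\norm{Z_\delta}_{L^p}\norm{u}_{L^1}\leq C|O|^{1/p'}\norm{F}_{L^p}^p,
\]
with $C$ independent of $O$. So $\Theta$ does not vanish almost everywhere. The statements on regularity now follow from \eqref{law1} and \eqref{law2}. In a ball, $u$ is radial by uniqueness, so all boundary points behave alike.

Part $(ii)$ follows from \eqref{law1}, since $|\log r|^{2/p-1}\to0$ for $p>2$.
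\end{proof}

\begin{remark}
a) By Corollary~\ref{cor:fail}\,$(i)$, Theorem~\ref{th:reg} is sharp for $n=2$. The integrability cannot be improved to $q=\infty$ for any $p$, the H\"older exponent can never exceed $s$, and it cannot reach $s$ if $p<2$.
\smallskip

b) The exponents and the constants in Theorem~\ref{th:law} do not depend on the horizon or on the cut-off function. These enter only through the coefficient $\Theta$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BCM} J.~C. Bellido, J.~Cueto, and C.~Mora-Corral. Non-local gradients in bounded domains motivated by continuum mechanics: Fundamental theorem of calculus and embeddings. {\em Adv. Nonlinear Anal.}, 12, 2023.

\bibitem{BGR} J.~C. Bellido, G.~Garc\'ia-S\'aez, and J.~C. Rueda-Ni\~no. Nonlocal gradient, the nonlocal Laplacian and maximum principles. {\em Preprint, arXiv:2607.13161}, 2026.

\bibitem{BB} K.~Bogdan and T.~Byczkowski. Potential theory for the $\alpha$-stable Schr\"odinger operator on bounded Lipschitz domains. {\em Studia Math.}, 133:53--92, 1999.

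\bibitem{BDR} J.~P. Borthagaray, L.~M. Del Pezzo, and J.~C. Rueda Ni\~no. Besov regularity of solutions to the Dirichlet problem for the Bessel $(p,s)$-Laplacian. {\em Preprint}.

\bibitem{BN} J.~P. Borthagaray and R.~H. Nochetto. Besov regularity for the Dirichlet integral fractional Laplacian in Lipschitz domains. {\em J. Funct. Anal.}, 284, 2023.

\bibitem{CS} G.~E. Comi and G.~Stefani. A distributional approach to fractional Sobolev spaces and fractional variation: existence of blow-up. {\em J. Funct. Anal.}, 277:3373--3435, 2019.

\bibitem{CKS} J.~Cueto, C.~Kreisbeck, and H.~Sch\"onberger. A variational theory for integral functionals involving finite-horizon fractional gradients. {\em Fract. Calc. Appl. Anal.}, 26, 2023. Numbering as in arXiv:2302.05569.

\bibitem{DE} L.~Diening and F.~Ettwein. Fractional estimates for non-differentiable elliptic systems with general growth. {\em Forum Math.}, 20:523--556, 2008.

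\bibitem{Esh} J.~D. Eshelby. The force on an elastic singularity. {\em Philos. Trans. Roy. Soc. London Ser. A}, 244:87--112, 1951.

\bibitem{Gri} P.~Grisvard. {\em Elliptic problems in nonsmooth domains}. Pitman, Boston, 1985.

\bibitem{Gru} G.~Grubb. Fractional Laplacians on domains, a development of H\"ormander's theory of $\mu$-transmission pseudodifferential operators. {\em Adv. Math.}, 268:478--528, 2015.

\bibitem{IM} A.~Iannizzotto and S.~Mosconi. Fine boundary regularity for the singular fractional $p$-Laplacian. {\em J. Differential Equations}, 412, 2024.

\bibitem{IMS} A.~Iannizzotto, S.~Mosconi, and M.~Squassina. Fine boundary regularity for the degenerate fractional $p$-Laplacian. {\em J. Funct. Anal.}, 279, 2020.

\bibitem{KS} C.~Kreisbeck and H.~Sch\"onberger. Quasiconvexity in the fractional calculus of variations: Characterization of lower semicontinuity and relaxation. {\em Nonlinear Anal.}, 215:Paper No. 112625, 2022.

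\bibitem{RS1} X.~Ros-Oton and J.~Serra. The Dirichlet problem for the fractional Laplacian: regularity up to the boundary. {\em J. Math. Pures Appl.}, 101:275--302, 2014.

\bibitem{RS2} X.~Ros-Oton and J.~Serra. The Pohozaev identity for the fractional Laplacian. {\em Arch. Ration. Mech. Anal.}, 213:587--628, 2014.

\bibitem{Sav} G.~Savar\'e. Regularity results for elliptic equations in Lipschitz domains. {\em J. Funct. Anal.}, 152:176--201, 1998.

\bibitem{SSS} A.~Schikorra, T.-T. Shieh, and D.~E. Spector. Regularity for a fractional $p$-Laplace equation. {\em Commun. Contemp. Math.}, 20, 2018.

\bibitem{Ser} J.~Serra. Regularity for fully nonlinear nonlocal parabolic equations with rough kernels. {\em Calc. Var. Partial Differential Equations}, 54:615--629, 2015.

\bibitem{SS1} T.-T. Shieh and D.~E. Spector. On a new class of fractional partial differential equations. {\em Adv. Calc. Var.}, 8:321--336, 2015.

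\bibitem{SS2} T.-T. Shieh and D.~E. Spector. On a new class of fractional partial differential equations II. {\em Adv. Calc. Var.}, 11:289--307, 2018.

\bibitem{Ste} E.~M. Stein. {\em Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}. Princeton University Press, Princeton, 1993.

\end{thebibliography}
\end{document}
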